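\documentclass[12pt]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}\newcommand{\Z}{\mathbb Z}
\newcommand{\cW}{\mathcal W}\newcommand{\cG}{\mathcal G}\newcommand{\ep}{\epsilon}
\newcommand{\av}[1]{\langle #1\rangle}
\title{The Least Willmore Energy of Long Conformal Tori}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Let $\cW_n(\tau)$ be the infimum of the Willmore energy of tori in $\R^n$ of conformal class $\tau=a+ib$. For all $n\ge5$ we determine the leading term of $8\pi-\cW_n(\tau)$ as $b\to\infty$, uniformly in $a$. For fixed $a\notin\Z$ it equals $64\pi^4b^3e^{-2\pi b}/\sin^2(\pi a)$. The minimizers degenerate to two round spheres joined by two necks. As the twist $a$ grows, these necks change from catenoids to Lagrangian catenoids. For $n=4$ we obtain a different formula with the same error term, and an unbounded open set of conformal classes whose minimizers have no continuous symmetry. No assumption is made on the symmetry or the normal bundle of the competing tori.
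\end{abstract}

\section{Introduction}
For $\tau=a+ib$ with $b>0$ let $T_\tau=\C/2\pi(\Z+\tau\Z)$. The least \emph{Willmore energy} of this conformal class is
\[
\cW_n(\tau):=\inf\Big\{W(f)=\int_{T_\tau}|H|^2\,dA\ \Big|\ f:T_\tau\to\R^n\text{ a smooth conformal immersion}\Big\}.
\]
The minimum of $\cW_n$ is $2\pi^2$, by Marques and Neves \cite{MN} for $n=3$ and by Ni and Wang \cite{NW} for all $n$. Much less is known about the function itself, which Bryant asked for in \cite{Br}. The bounds of \cite{LY,MR} are sharp for the square class and, if $n\ge5$, for the hexagonal class. Ndiaye and Sch\"atzle \cite{NS1,NS2} found the minimizers in certain rectangular classes. Heller and Ndiaye \cite{HN} treated certain non-rectangular classes near the square for $n=3$. Knopf, Pe\~na Hoepner and Schmidt \cite{KPS} used the sinh-Gordon equation to construct constrained Willmore tori in $\R^4$ in every class, and conjectured that they minimize near $\tau=i$.

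Here we study the end $b\to\infty$ of the moduli space. It is known that $\liminf\cW_n\ge8\pi$ there \cite{KS1,KL}, and that $\cW_n\le8\pi$ for $n\ge4$ \cite{LS}. Degenerating sequences with energy tending to $8\pi$ are described qualitatively in \cite{SSW}. We find the law by which $\cW_n$ approaches $8\pi$. The twist enters only through
\[
q:=\frac{e^{\pi b}\sin^2(\pi a)}{8\pi^2b^2}.
\]
For every $n\ge4$ we prove that, uniformly in $a$,
\begin{equation}\label{main}
\cW_n(\tau)=8\pi-32\pi^2b\,e^{-\pi b}\Big(\psi_n(q)+o\big(\tfrac1{1+q}\big)\Big)\qquad(b\to\infty),
\end{equation}
where
\[
\psi_4(q):=\Big(\max\big\{0,1-\sqrt{q/2}\big\}\Big)^2,\qquad
\psi_n(q):=\sup_{0\le\delta<1}\Big(\delta-\frac{q\,\delta^2}{1-\delta^2}\Big)\quad(n\ge5).
\]
The function $\psi_5$ is positive, with $\psi_5(0)=1$ and $4q\psi_5(q)\to1$ as $q\to\infty$. So for $n\ge5$ formula \eqref{main} gives the leading term for every twist. We also determine the limiting shape of the minimizers. Our results are asymptotic: we do not obtain the exact value of $\cW_n(\tau)$ at finite $b$.

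Comparison surfaces made of spheres and necks go back to Kusner \cite{Ku}, and lowering the energy by a suitable gluing to Bauer and Kuwert \cite{BK}. Averages over the short closed geodesics are also the main tool in \cite{NW}. Our lower bound rests on a different device. We cut the torus into four annuli and choose a separate point at infinity for each, which isolates the exponentially small interaction of the two necks.\vspace{3mm}

\noindent{\bf Outline of the Paper.} Section~\ref{sec:rough} shows that a long torus with $W\le8\pi$ consists of two sheets and two necks. Section~\ref{sec:half} estimates the Fourier coefficients on one half of a sheet. In Section~\ref{sec:inter} we bound the energy gained by the necks and the energy lost to the twist. Section~\ref{sec:constr} constructs tori which attain these bounds. In Section~\ref{sec:final} we deduce \eqref{main} and describe the minimizers.

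\section{Two Spheres and Two Necks}\label{sec:rough}
We fix $n\ge4$ and put
\[
L=2\pi b,\qquad\ep=e^{-L/4},\qquad s=|\sin(\pi a)|.
\]
Then $q=s^2/(2L^2\ep^2)$ and $32\pi^2be^{-\pi b}=16\pi L\ep^2$. A map on $T_\tau$ is a map $f(x,y)$ with
\begin{equation}\label{periodic}
f(x+2\pi,y)=f(x+2\pi a,y+L)=f(x,y).
\end{equation}
On each \emph{level} $y=\text{const}$ we write $\av h$ for the mean of a function $h$, $h_k=\av{he^{-ikx}}$ and $\|h\|^2=\av{|h|^2}$. A prime denotes $d/dy$, and a dot the complex bilinear product on $\C^n$. A \emph{null vector} is an $A\in\C^n$ with $|A|=1$ and $A\cdot A=0$. Its \emph{plane} is spanned by $\Re A$ and $\Im A$.

For a conformal immersion with metric $e^{2u}(dx^2+dy^2)$ we set
\[
\phi=\tfrac1{\sqrt2}(f_y-if_x),\quad g=\sqrt2e^{2u}H,\quad r=\|\phi\|,\quad U=\av u,\quad\omega=\|e^uH\|.
\]
Since $\Delta f=2e^{2u}H$, we have
\begin{equation}\label{ode}
\phi\cdot\phi=0,\qquad|\phi|=e^u,\qquad\phi_k'=k\phi_k+g_k,\qquad|g_k|\le\sqrt2\,\omega r.
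\end{equation}
We sum over $k$ by means of the inequality
\begin{equation}\label{hardy}
\sum_{k\ge0}\Big(\int_0^\infty e^{-(k+\frac12)\xi}h(\xi)\,d\xi\Big)^2\le2\pi\int_0^\infty h^2\,d\xi\qquad(h\ge0).
\end{equation}
It holds because the Laplace transform of $h$ is decreasing, and because this transform has norm $\sqrt\pi$ on $L^2(0,\infty)$ by Hilbert's inequality.

A \emph{chart} of $f$ is a map $M\circ f$ with a M\"obius transformation $M$, considered where it is finite. If $M$ has conformal factor $e^\lambda$, then $|H|^2dA$ changes by $-\Delta_f\lambda\,dA$, because $(|H|^2-K)dA$ is invariant. Let $\iota(p)=p/|p|^2$, and mark the quantities of $\hat f=\iota\circ f$ by a hat. Then
\begin{equation}\label{invert}
\hat U=U-2t,\qquad\hat\omega^2=\omega^2+2t''\qquad\text{with }t=\av{\log|f|}.
\end{equation}
More generally, cut the torus along levels into consecutive annuli $Z_i$, each with its own chart. The divergence theorem gives, for any immersion,
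\begin{equation}\label{cut}
W=\sum_i\int_{Z_i}|H_i|^2dA_i+\sum_i\oint_{Z_i\cap Z_{i+1}}\partial_\nu(\lambda_i-\lambda_{i+1}).
\end{equation}
Here $\nu$ is the unit conormal pointing into $Z_{i+1}$, and we integrate with respect to arc length. Where $f$ is conformal, a boundary term equals $2\pi\av{\lambda_i-\lambda_{i+1}}'$.

In this section and in Section~\ref{sec:inter} we consider a sequence of conformal immersions with
\[
L\to\infty\qquad\text{and}\qquad W\le8\pi.
\]
We suppress its index and pass to subsequences where needed. From $K\le|H|^2$ and $\int K\,dA=0$ we get $\int|K|\,dA\le16\pi$.

\begin{lemma}\label{factor}
Every chart which is finite on $T_\tau$ has the following properties, with an absolute constant $C$.
\begin{enumerate}
\item $|U'|\le4$.
\item There is an $x_0$ with $|u(x_0,y)-U(y)|\le C$ for all $y$.
\item If $\int_{y-1}^{y+1}\omega^2\le\frac14$, then $e^{U(y)}\le r(y)\le Ce^{U(y)}$.
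\end{enumerate}
\end{lemma}
\begin{proof}
Part 1 follows from $U''=-\av{Ke^{2u}}\ge-\omega^2$ and periodicity. On the cylinder $\C/2\pi\Z$ we have $u-U=G*(Ke^{2u})$ with $G=-\frac1{2\pi}\log|1-e^{-|y|+ix}|$. For $|x|\le\pi$,
\[
|G|\le Ce^{-|y|}\big(1+\log\tfrac\pi{|x|}\big),\qquad-C\le G\le C+\tfrac1{2\pi}\log\tfrac\pi{|x|}.
\]
The first bound gives $\av{\sup_y|u-U|}\le C$, hence part 2.

For part 3 we argue as in \cite{BM}. The curvature outside $[y-1,y+1]$ and the negative curvature contribute at most $C$ to $u-U$. The remaining curvature has mass at most $\pi/2$. So Jensen's inequality gives $1\le\av{e^{2(u-U)}}\le C\av{|x|^{-1/2}}$.
\end{proof}

Let $\kappa=\av{e^{2u}(|H|^2+|K|)}$. A sequence of levels $y_*$ is \emph{flat} if $\int_{y_*-R}^{y_*+R}\kappa\to0$ for every fixed $R$.

\begin{lemma}\label{flat}
For flat levels there are a subsequence, an integer $m\ne0$ and a null vector $A$ such that $U'(y_*)\to m$ and $\phi(x,y_*+y)/r(y_*)\to Ae^{m(y+ix)}$ in the norm $\|\cdot\|$, locally uniformly in $y$. Hence, locally uniformly,
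\[
\frac{f(x,y_*+y)-f_0(y_*)}{r(y_*)}\to P:=\tfrac{\sqrt2}m\Re\big(Ae^{m(y+ix)}\big).
\]
\end{lemma}
\begin{proof}
The functions $U'(y_*+y)$ subconverge to a constant $m$. By Lemma~\ref{factor} the ratio $r(y_*+y)/r(y_*)$ is comparable to $e^{my}$ in the limit. By \eqref{ode} each normalized $\phi_k$ converges to some $A_ke^{ky}$.

Integrating \eqref{ode} over a unit interval and using \eqref{hardy}, we see that the normalized modes $|k|>N$ have norm $O(e^{-N})+o(1)$. So the convergence holds in norm. As $\sum|A_k|^2e^{2ky}$ is comparable to $e^{2my}$ on $\R$, only $k=m$ occurs. Finally $m\neq0$, because $\phi_0$ is real and $\phi\cdot\phi=0$.
\end{proof}

A chart \emph{concentrates} at the levels $y_*$ if $\int_{y_*+R_*}^{y_*+L-R_*}\omega^2\to0$ for every sequence $R_*\to\infty$ with $R_*\le L/2$. The next lemma is an approximate form of the Li--Yau inequality at a double point.

\begin{lemma}\label{double}
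Let $U$ be minimal at $y=0$. Then $W\to8\pi$. After a translation of $\R^n$, the chart $\hat f$ is finite and concentrates at $0$. Moreover $t'(\pm R_*)\to\pm1$ and $\int_{-R_*}^{R_*}\omega^2\to0$ if $R_*\to\infty$ slowly enough.
\end{lemma}
\begin{proof}
We may assume that $U'(\pm R)$ and $\int_{-R}^R\kappa$ converge for all $R\in\mathbb N$. The limits of these integrals are bounded. So for slowly growing $R_*$ the levels $\pm R_*$ are flat and $U'(\pm R_*)\to m_\pm$. Also $|U'-m_\pm|\le\frac12$ on $\pm[R_0,2R_*]$ for a fixed $R_0$. Lemma~\ref{flat} and the minimality of $U(0)$ give $m_+\ge1$ and $m_-\le-1$.

Choose the origin off the surface and within distance $e^{U(0)}$ of $f(x_0,0)$. Lemma~\ref{factor} gives $|f(x_0,y)|\le Ce^{U(y)}$ for $|y|\le2R_*$. So near $\pm R_*$ the maps $f/r(\pm R_*)$ subconverge to $p+P$, with a constant $p$ such that $|p+P(x_0,y)|\le Ce^{m_\pm y}$. This forces $p=0$, and so $t'(\pm R_*)\to m_\pm$. By \eqref{invert},
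\[
4\ge\frac W{2\pi}\ge\int_{-R_*}^{R_*}\hat\omega^2=\int_{-R_*}^{R_*}\omega^2+2(m_+-m_-)+o(1).
\]
All assertions follow.
\end{proof}

In the following theorem we call the levels $0$ and $L_1$ the \emph{necks}, and $(0,L_1)$ and $(L_1-L,0)$ the \emph{upper} and \emph{lower sheet}. Levels are \emph{interior} if their distance to the necks tends to infinity.

\begin{theorem}\label{rough}
After a shift of $y$ there are $L_1=\frac L2+o(L)$ and a chart $f$ omitting $0$ and $\infty$ with the following properties.
\begin{enumerate}
\item $\hat f$ concentrates at $0$, and $f$ concentrates at $L_1$.
\item At interior levels $y_*$ of the upper or lower sheet, respectively, $f(x,y_*\pm y)/r(y_*)$ subconverges as in Lemma~\ref{flat} to $\sqrt2\Re(Ae^{y+ix})$, with a null vector $A$.
\item There are constants $R_0,C_0$ such that for $0\le y_1\le y_2\le L_1-R_0$
\begin{equation}\label{growth}
C_0^{-1}e^{\frac78(y_2-y_1)}\le\frac{r(y_2)}{r(y_1)}\le C_0e^{\frac98(y_2-y_1)},
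\end{equation}
and $|f|\le C_0r$ on these levels. The same holds for $f(x,-y)$ and $\hat f(x,L_1\pm y)$, up to distance $R_0$ from the other neck.
\item There are interior levels $c_\pm$ of the two sheets with $c_+-c_-=\frac L2$ and $t(c_\pm)=0$.
\end{enumerate}
\end{theorem}
\begin{proof}
Lemma~\ref{double} gives a chart which concentrates at some level. Applying the lemma again to this chart gives part 1 for some $L_1\in[0,L)$. Since $\int_{-R_*}^{R_*}\omega^2\to0$, both $L_1$ and $L-L_1$ tend to infinity. By \eqref{invert} we have $|t'|\le2$, and $t'\to\pm1$ at all interior levels of the respective sheet. The periodicity of $t$ gives $L_1=\frac L2+o(L)$. The function $t(y)-t(y-\frac L2)$ changes sign on $[\frac L8,\frac{3L}8]$, so a dilation achieves part 4.

Consider flat interior levels of the upper sheet. If $|f_0|/r\to\infty$ there, then $t'\to0$, which is false. So $f/r(y_*)$ subconverges to some $p+P$. The derivative $\av{\log|p+P|}'$ tends to $m$ as $my\to\infty$. If $p\ne0$, it tends to $0$ as $my\to-\infty$. Hence $m=1$ and $p=0$.

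Any interior levels of this sheet lie between flat interior levels $y_1<y_2$, at diverging distance from both. As $|K|\le2|H|^2-K$, we have $\int_{y_1}^{y_2}\kappa\le\int_{y_1}^{y_2}(3\omega^2+U'')\to0$. So all interior levels are flat. This proves part 2 for the upper sheet, and the lower sheet is symmetric.

Consequently there is an $R_0$ such that eventually $|U'-1|\le\frac18$, $|\hat U'+1|\le\frac18$ and $\frac r2\le|f|\le2r$ on $[R_0,L_1-R_0]$. Part 3 now follows from part 1 and Lemma~\ref{factor}. Within distance $R_0$ of a neck, the bound on $|f|$ or $|\hat f|$ is obtained by integrating along $x=x_0$ and then along the level.
\end{proof}

\section{Half Sheets}\label{sec:half}
The \emph{deviation} of a conformal immersion at a level is
\[
d=\|\phi-\phi_1e^{ix}\|/r\in[0,1].
\]
It is invariant under similarities. A \emph{half sheet} is a conformal immersion of the annulus $0\le y\le Y$ which obeys \eqref{growth}. Its \emph{energy} is $E=\int_0^Y\omega^2$ and its \emph{flux} is $F=f_0'(0)=\sqrt2\phi_0(0)$. We set
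\[
\Omega(y)^2=\int_0^Ye^{-|y-\xi|/2}\omega(\xi)^2d\xi,\qquad\text{so that}\qquad\Omega^2\le E,\quad\int_0^Y\Omega^2\le4E.
\]
Let $\phi_{\ge2}$ and $\phi_{\le0}$ denote the corresponding parts of the Fourier series of $\phi$.

\begin{lemma}\label{half}
Let $E$, $d(Y)$ and $1/Y$ be sufficiently small. Then the following holds, with constants depending only on $C_0$.
\begin{enumerate}
\item $\|\phi_{\ge2}\|\le Cr\big(\Omega+e^{-(Y-y)/2}d(Y)\big)$ and $\|\phi_{\le0}\|\le|F|+e^{-y}r(0)+Cr\Omega$.
\item $|\phi_1|\ge r/C$ and $|\phi_1(y)|=e^{y+O(\sqrt E)}|\phi_1(0)|$.
\item The \emph{direction} $A=\phi_1/|\phi_1|$ obeys $|A'|\le\omega+\varrho$ and $|A'\cdot A|+|A'\cdot\bar A|\le\varrho$, where $\int_0^Y\varrho\le C\sqrt E$.
\item $|f_0(Y)-f_0(0)-YF|\le Cr(Y)\sqrt E$.
\end{enumerate}
\end{lemma}
\begin{proof}
For $k\ge2$ and for $k\le0$, respectively, \eqref{ode} gives
\begin{align*}
\phi_k(y)&=e^{-k(Y-y)}\phi_k(Y)-\int_0^{Y-y}e^{-(k-\frac32)\xi}\,e^{-\frac32\xi}g_k(y+\xi)\,d\xi,\\
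\phi_k(y)&=e^{ky}\phi_k(0)+\int_0^ye^{-(|k|+\frac12)\xi}\,e^{\frac12\xi}g_k(y-\xi)\,d\xi.
\end{align*}
By \eqref{growth}, $e^{-3\xi/2}|g_k(y+\xi)|$ and $e^{\xi/2}|g_k(y-\xi)|$ are at most $Cr(y)e^{-3\xi/8}\omega(y\pm\xi)$. So \eqref{hardy} and \eqref{growth} prove part 1.

In particular $\int_0^Yd^2\le C$, and $d\le\frac12$ on $[R_1,Y]$ for a constant $R_1$. For $y\le R_1$ we have $\phi_1(y)=e^{y-R_1}\phi_1(R_1)+O(r\sqrt E)$. Hence $|\phi_1|\ge r/C$ everywhere.

Let $\tilde\phi=\phi-\phi_1e^{ix}$. As $\phi$ is tangential, the normal part of $\phi_1$ has length at most $\min\{|\phi_1|,|\tilde\phi|\}$. The product of this minimum with $e^u\le|\phi_1|+|\tilde\phi|$ is at most $2|\phi_1||\tilde\phi|$. Since $g$ is normal,
\[
|g_1\cdot\phi_1|+|g_1\cdot\bar\phi_1|\le Cd\,\omega|\phi_1|^2.
\]
Next, $\av{|e^{2u}-|\phi_1|^2|}\le Cdr^2$. So every unit vector $w\in\C^n$ satisfies
\[
\Re(g_1\cdot\bar w)\le\sqrt2\,\omega\,\av{e^{2u}|\Re(we^{ix})|^2}^{1/2}\le(1+Cd)\,\omega|\phi_1|.
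\]
Now $\phi_1'=\phi_1+g_1$ gives parts 2 and 3, with $\varrho=Cd\omega$. Part 4 follows from Taylor's formula, $|f_0''|\le2\omega r$ and \eqref{growth}.
\end{proof}

The next lemma governs the passage from one half of a sheet to the other.

\begin{lemma}\label{circle}
Let $f_0=0$ and let $d$ be sufficiently small at the level $y=0$. At this level:
\begin{enumerate}
\item $f=\sqrt2\Re(\phi_1e^{ix})+O(rd)$ and $|f|=r(1+O(d))$ uniformly, and $\|f_y-f\|\le Crd$.
\item The field $\phi$ of the map $\hat f(x,-y)$ differs from $r^{-2}\phi$ by at most $Cd/r$ in norm.
\item $t'\ge1-Cd^2$.
\end{enumerate}
\end{lemma}
\begin{proof}
From $\phi\cdot\phi=0$ we get $\phi_1\cdot\phi_1=O(r^2d)$. Part 1 follows from $f_x=-\sqrt2\Im\phi$ and $f_y=\sqrt2\Re\phi$.

Write $f=e^h\zeta$ with $|\zeta|=1$. By part 1 the quantities $\|h_x\|$, $\|h_y-1\|$, $\|\zeta_y\|$ and $|\av\zeta|$ are $O(d)$. Part 2 follows from $\nabla\hat f=|f|^{-2}(\nabla f-2f\nabla h)$. Conformality and Wirtinger's inequality give
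\[
\|h_y\|^2\ge\|\zeta_x\|^2-\|\zeta_y\|^2\ge1-|\av\zeta|^2-\|\zeta_y\|^2\ge1-Cd^2.
\]
Part 3 follows, since $2t'=1+\|h_y\|^2-\|h_y-1\|^2$.
\end{proof}

\section{The Interaction of the Necks}\label{sec:inter}
For null vectors $A,B$ we define $\sigma\ge0$ by
\[
\sigma^2=1-|A\cdot\bar B|^2-|A\cdot B|^2.
\]
This is the squared length of the part of $B$ orthogonal to $A$ and $\bar A$. If $F\in\R^n$ is orthogonal to $A$ and $B$, and $|F|^2=4A\cdot\bar B$, then
\begin{equation}\label{neck}
N(x,y)=\sqrt2\,\Re\big((Ae^y+Be^{-y})e^{ix}\big)+yF
\end{equation}
is conformal and harmonic, with $\phi=Ae^{y+ix}-\bar Be^{-y-ix}+F/\sqrt2$.

We return to the sequence of Theorem~\ref{rough} and define its \emph{gain} as
\[
\cG=\frac{8\pi-W}{16\pi L\ep^2}\ge0.
\]

\begin{theorem}\label{inter}
Along a subsequence, and up to similarities and a bounded shift of $y$, the maps $f$ converge near the neck $y=0$ to a map \eqref{neck}, in the sense of Lemma~\ref{flat}. The two sheets converge to the planes of $A$ and $B$. Let $\delta_*=A\cdot\bar B$.

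There is a constant $C$ with the following property. For every large $R$ there are non-negative sequences $\delta\to\delta_*$ and $\theta=O(1)$ with
\begin{align}
\cG&\le(1+o(1))\,\delta-\big(1-\tfrac CR\big)\theta+O(L\ep^2),\label{gain}\\
q\delta^2&\le(\sigma^2+o(1))\,\theta.\label{cost}
\end{align}
If $\liminf(1+q)\cG>0$, then the planes of $A$ and $B$ lie in a common hyperplane.
\end{theorem}
\begin{proof}
We fix $R$. Constants $C$ do not depend on $R$, whereas $O$ and $o$ may.\vspace{2mm}

1. \emph{Choice of the charts.} On the upper sheet let $D(y)$ be the infimum of $d(y)$ over all charts which are finite on this level. Let $I=[c_+-R,c_++R]$. Choose $y_+\in I$ and a chart $f^+=M_+\circ f$ whose deviation $d_+$ at $y_+$ obeys
\begin{equation}\label{choice}
d_+\le2\inf_ID+\ep^2.
\end{equation}
Theorem~\ref{rough} shows that $d_+\to0$ and $r(y_+)=e^{O(1)}$. We normalize $f^+$ to have mean $0$ and the same $r$ as $f$ at $y_+$.

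After composing $f^+$ with an orthogonal map we may assume $M_+\to\mathrm{id}$. Indeed, by Lemma~\ref{circle} we can arrange that $f$ and $f^+$ subconverge on this level to the same parametrized circle about $0$, and $f_y$ and $f_y^+$ to its position vector. Then $M_+$ is bounded. Any limit fixes this circle pointwise, together with its radial normal field. So it fixes the plane of the circle pointwise and is orthogonal.

In the same way, with $y$ reversed, we choose $y_-$, $f^-$ and $d_-$ on the lower sheet. Let
\[
S_\beta(p)=\iota(\iota(p)+\beta)=\frac{p+|p|^2\beta}{1+2\beta\cdot p+|\beta|^2|p|^2}.
\]
The conformal factor of $S_\beta$ is the reciprocal of the denominator. After composing $f^-$ with a linear similarity which tends to the identity, there are vectors $\alpha,\beta\to0$ with
\begin{equation}\label{transition}
f^-=\alpha+S_\beta(f^+),\qquad\text{equivalently}\qquad\hat f^+=-\beta+S_{-\alpha}(\hat f^-).
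\end{equation}
We number four pieces by $i=1,2,3,4$:
\[
f^+\text{ on }[0,y_+],\quad f^-\text{ on }[y_-,0],\quad\hat f^+\text{ on }[y_+,L_1],\quad\hat f^-\text{ on }[L_1-L,y_-].
\]
Each is parametrized by $x$ and the distance from its neck. The maps $f$, respectively $\hat f$, are bounded on these pieces, and the changes of chart tend to the identity. So by Theorem~\ref{rough} the pieces are half sheets with constant $2C_0$, and their total energy $E$ tends to $0$. By Lemma~\ref{circle} their deviations at the \emph{cuts} $y_\pm$ are at most $Cd_\pm$.

Let $Y_i$ be their lengths and $F_i$ their fluxes. Let $\rho_i$ and $A_i$ be the values of $|\phi_1|$ and of the direction at the neck. Lemma~\ref{half} gives $\rho_i=e^{-Y_i+O(1)}$. It also shows that $\rho_1/\rho_2$ and $\rho_3/\rho_4$ are bounded above and below. Both $Y_1+Y_2$ and $Y_3+Y_4$ equal $\frac L2+O(1)$, and $r\hat r\to1$ at the cuts. Therefore
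\begin{equation}\label{scales}
Y_i=\tfrac L4+O(1),\qquad\rho_i=\ep\,e^{O(1)},\qquad\rho_1\rho_2\rho_3\rho_4=(1+o(1))\ep^4.
\end{equation}
We put $\gamma=\max|F_i|=O(\ep)$ and $\eta^2=E+\gamma^2+\ep^4$.\vspace{2mm}

2. \emph{The deviation at the cuts.} On $I$ the function $D$ is at most $C$ times the deviation of piece 1 or piece 3. For piece 3 this follows from Lemma~\ref{circle}, applied after subtracting the mean on the level. Part 1 of Lemma~\ref{half} gives
\[
2R\inf_ID^2\le\int_ID^2\le C(E+d_+^2)+O(\gamma^2+\ep^4).
\]
For large $R$ we can absorb $d_+^2$ by \eqref{choice}. The same holds for $d_-$, so
\begin{equation}\label{dev}
d_\pm^2\le\tfrac CRE+O(\gamma^2+\ep^4).
\end{equation}

3. \emph{The energy.} The charts have mean zero at the cuts. By part 4 of Lemma~\ref{half}, piece $i$ therefore has mean $-Y_iF_i+O(\eta)$ at its neck. We take means in \eqref{transition} at the two necks and use $S_\beta(p)=p+O(|\beta||p|^2)$. This gives
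\begin{equation}\label{ab}
\begin{aligned}
|\alpha|&\le(\tfrac14+o(1))L(|F_1|+|F_2|)+O(\eta),\\
|\beta|&\le(\tfrac14+o(1))L(|F_3|+|F_4|)+O(\eta).
\end{aligned}
\end{equation}
At the necks all four pieces have size $O(L\ep+\eta)$. So there the differentials of the transition maps differ from the identity by
\[
O\big((L\gamma+\eta)(L\ep+\eta)\big)=O(L^2\ep\eta+\eta^2)=o(\eta).
\]
Hence at each neck the differentials of the two charts agree up to $o(\ep\eta)$ in norm. In particular $F_1+F_2$ and $F_3+F_4$ are $o(\ep\eta)$.

Now we apply \eqref{cut} and divide by $2\pi$. By Lemma~\ref{circle} each cut contributes at least $2-Cd_\pm^2$. The neck $y=0$ contributes
\begin{equation}\label{jump}
-\av{\log(1+2\beta\cdot f^++|\beta|^2|f^+|^2)}'=-2\beta\cdot F_1+O(|\beta|^2\ep).
\end{equation}
In the same way the other neck contributes at least $-2|\alpha||F_4|-O(|\alpha|^2\ep)$. Both error terms are $o(\eta^2)$. We insert \eqref{dev} and \eqref{ab}, and estimate $O(\gamma\eta)$ by $\eta^2/R+O(\gamma^2)$. The result is
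\begin{equation}\label{energy}
\frac W{2\pi}-4\ge\big(1-\tfrac CR\big)\eta^2-(2+o(1))L|F_1||F_3|-O(\gamma^2+\ep^4).
\end{equation}
As $W\le8\pi$, the sequence $\theta:=\eta^2/(8L\ep^2)$ is bounded.\vspace{2mm}

4. \emph{Conformality at the necks.} Reversing $y$ replaces $\phi$ by $-\bar\phi$. So part 1 of Lemma~\ref{half}, applied to pieces 1 and 2, shows that at $y=0$ the chart $f^+$ has
\begin{equation}\label{waist}
\phi=\rho_1A_1e^{ix}-\rho_2\bar A_2e^{-ix}+F_1/\sqrt2+O(\ep\eta)
\end{equation}
in norm. Put $\delta_0=|F_1|^2/(4\rho_1\rho_2)$. The Fourier coefficients of $\phi\cdot\phi=0$ give, for $i=1,2$,
\begin{equation}\label{conf}
A_1\cdot\bar A_2=\delta_0+O(\eta),\qquad A_i\cdot F_1=O(\ep\eta),\qquad A_i\cdot A_i=O(\eta).
\end{equation}
By \eqref{periodic} the same relations hold at the other neck for $A_3$, $e^{-2\pi ia}A_4$, $F_3$ and $\delta_1=|F_3|^2/(4\rho_3\rho_4)$. Thus $A_3\cdot\bar A_4=e^{-2\pi ia}\delta_1+O(\eta)$. We define $\delta=\sqrt{\delta_0\delta_1}$. By \eqref{scales},
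\begin{equation}\label{fluxes}
|F_1||F_3|=(4+o(1))\,\ep^2\delta.
\end{equation}

We pass to a subsequence with $A_1\to A$ and $A_2\to B$. Since $M_\pm\to\mathrm{id}$, these limits can be read off from $f$ and do not depend on $R$. The convergence to \eqref{neck} follows from \eqref{waist}, \eqref{conf} and $E\to0$, as in the proof of Lemma~\ref{flat}.\vspace{2mm}

5. \emph{The twist.} Along the upper sheet the direction moves from $A_1$ to $A_3$, and along the lower sheet from $A_2$ to $A_4$. At each cut it jumps by $O(\eta)$, by Lemma~\ref{circle} and \eqref{dev}. The integral of $\omega$ over all four pieces is at most $\sqrt{LE}\le\sqrt L\eta\to0$. So the directions stay within $o(1)$ of $A$ and $B$. This identifies the limits of the sheets.

By part 3 of Lemma~\ref{half}, the velocity of each direction is orthogonal to this direction and to its conjugate, up to $\varrho$. If we move first one direction and then the other, their Hermitian product therefore changes with speed at most $(\sigma+o(1))\omega+C\varrho$. With step 4 we conclude
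\[
(\delta_0-\delta_1)^2+4s^2\delta^2=|\delta_0-e^{-2\pi ia}\delta_1|^2\le(\sigma^2+o(1))L\eta^2.
\]
This proves \eqref{cost} and $\delta\to\delta_*$. It also gives $\delta_0,\delta_1\le\delta+O(\sqrt L\eta)$. Hence
\[
\gamma^2=O(\ep^2\delta+\ep^2\sqrt L\eta)=O(\ep^2\delta+\eta^2/L+L^2\ep^4).
\]
Inserting this and \eqref{fluxes} in \eqref{energy} proves \eqref{gain}.

Finally let $\liminf(1+q)\cG>0$. Since $(1+q)L\ep^2\to0$, inequality \eqref{gain} gives $\theta=O(\delta)$, and so $\eta^2=o(\delta)$. One of $\delta_0,\delta_1$ is at least $\delta$. By \eqref{conf} the normalized flux of that neck subconverges to a unit vector orthogonal to $A$ and $B$.
\end{proof}

\section{Explicit Construction of Comparison Tori}\label{sec:constr}
We now show that the estimates of Theorem~\ref{inter} are attained.

\begin{theorem}\label{constr}
Consider sequences of classes $\tau$ with $L\to\infty$, and of null vectors $A,B$ with $\delta:=A\cdot\bar B\ge0$, $q\delta^2=O(1)$ and $\liminf\sigma>0$. If $\delta>0$, assume that $A$ and $B$ are orthogonal to the last basis vector $e_n$. Then
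\[
\frac{8\pi-\cW_n(\tau)}{16\pi L\ep^2}\ge(1-o(1))\,\delta-(1+o(1))\frac{q\delta^2}{\sigma^2}-O(\ep^2).
\]
\end{theorem}
\begin{proof}
Put $\ell=L/4$, $F=2\ep\sqrt\delta\,e_n$ and $\gamma=|F|$. The hypothesis on $q$ means $s\delta=O(L\ep)$.\vspace{2mm}

1. \emph{The directions.} Let $z:[0,2\ell]\to\C$ run smoothly along the segment from $\delta$ to $e^{-2\pi ia}\delta$. We take it constant within distance $1$ of the ends and affine on $[2,2\ell-2]$, with $|z'|\le2s\delta/(2\ell-4)$ and $z''=O(s\delta/L)$. Starting from the given vectors we solve
\[
A'=\frac{z'B^\perp}{2|B^\perp|^2},\qquad B'=\frac{\bar z'A^\perp}{2|A^\perp|^2}.
\]
Here $B^\perp$ is the part of $B$ orthogonal to $A$ and $\bar A$, and $A^\perp$ is defined symmetrically. The solutions are null vectors orthogonal to $F$, with $A\cdot\bar B=z$. They move by $O(s\delta)=o(1)$. So they exist on $[0,2\ell]$, and their speed is at most
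\[
v=(1+o(1))\frac{2s\delta}{\sigma L}=O(\ep).
\]
We set $\check A(y)=A(2\ell-y)$ and $\check B(y)=e^{-2\pi ia}B(2\ell-y)$. Then $\check A(0)\cdot\overline{\check B(0)}=\delta$.\vspace{2mm}

2. \emph{The surface.} Let $\chi$ be a fixed cutoff function of $y-\ell$, equal to $1$ for $y\le\ell-2$ and to $0$ for $y\ge\ell-1$. For $0\le y\le\ell$ let
\[
X^\pm_{A,B}(x,y)=\sqrt2\,\ep\,\Re\big((A(y)e^y+\chi B(0)e^{-y})e^{ix}\big)\pm\chi\,(y-\ell)F.
\]
We define four pieces by
\begin{align*}
f^+(x,y)&=X^+_{A,B},&\hat f^+(x,2\ell-y)&=X^+_{\check A,\check B},\\
f^-(x,-y)&=X^-_{B,A},&\hat f^-(x,2\ell+y)&=X^-_{\check B,\check A}.
\end{align*}
Near $y=\ell$ we have $f^+=\sqrt2\Re(A(y)e^{y-\ell+ix})$, and $\hat f^+$ continues its inversion smoothly. By \eqref{periodic} the same holds for $f^-$ and $\hat f^-$ at the other cut.

Near each neck both pieces are, up to a similarity, parts of one map \eqref{neck}. Their continuations across the neck obey $f^-=f^++2\ell F$ and $\hat f^-=\hat f^++2\ell F$. Put $\alpha=\beta=2\ell F$. Within distance $1$ of the first neck we add to $f^-$ a cutoff of $S_\beta(f^+)-f^+$. At the second neck we add to $\hat f^+$ a cutoff of $S_{-\alpha}(\hat f^-)-\hat f^-$. These corrections have $C^2$-norm $O(L^3\ep^2\gamma)=o(\ep\gamma)$. Now \eqref{transition} holds near the necks. So the four pieces are charts of one smooth map $T_\tau\to\R^n\cup\{\infty\}$, which is conformal near the necks.\vspace{2mm}

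3. \emph{The energy.} Let $X$ be one of the corrected pieces, and let $A,B$ denote its two paths. Put $\rho=\ep e^y$ and
\[
h(y)=ve^{-y}+v^2+(\gamma+\ep^2)(e^{-y}+e^{y-\ell}).
\]
Then $\int_0^\ell h=O(\ep)$ and $\int_0^\ell(vh+h^2)=O(v^2+\gamma^2+\ep^4)$. Differentiation gives $|\nabla^2X|=O(\rho)$ and
\begin{align*}
\phi&=\ep\big(Ae^{y+ix}-\overline{B(0)}e^{-y-ix}\big)\pm F/\sqrt2+\rho\,\Re(A'e^{ix})+O(\rho h),\\
\Delta X&=2\sqrt2\,\rho\,\Re(A'e^{ix})+O(\rho h).
\end{align*}
Since $\liminf\sigma>0$, the quantity $|A\cdot B(0)|$ stays away from $1$. So $|\phi|$ is comparable to $\rho$, and $|\phi|\ge|\phi\cdot\bar A|\ge\rho(1-O(e^{-y}+h))$. We also have $A'\cdot A=A'\cdot\bar A=0$ and $A\cdot\overline{B(0)}=\delta+O(vy)$. Hence $\phi\cdot\phi=O(\rho^2h)$. So $X$ is an immersion with Beltrami coefficient $\mu=O(h)$, and
\[
|H|^2dA\le\big(1+O(e^{-y}+h)\big)\big(\sqrt2|\Re(A'e^{ix})|+O(h)\big)^2dx\,dy.
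\]
After division by $2\pi$, the four pieces contribute at most $Lv^2+O(v^2+\gamma^2+\ep^4)$ to \eqref{cut}. Each cut is a unit circle about $0$ and contributes at most $2$. As in \eqref{jump}, each neck contributes $-L\gamma^2+o(\gamma^2)$. Altogether
\begin{equation}\label{test}
\frac W{2\pi}\le4+(1+o(1))\frac{4s^2\delta^2}{\sigma^2L}-(8-o(1))L\ep^2\delta+O(\ep^4).
\end{equation}

4. \emph{The conformal class.} Let $w=x+iy$. The induced metric has a holomorphic form
\[
k\,(dw+\mu\,d\bar w)=dw+m\,d\bar w+d\vartheta,
\]
with functions $k,\vartheta$ on $T_\tau$ and a constant $m$. In $L^2(T_\tau)$ we have $\|k-1\|=\|\vartheta_w\|=\|\vartheta_{\bar w}\|\le\|\mu k\|$. As $|\mu|\le\frac12$, this gives $\|k-1\|\le2\|\mu\|$. Hence $2\pi L|m|=|\int\mu k|\le2\int|\mu|=O(\ep)$. The conformal class of our surface is therefore
\[
\tilde\tau=\frac{\tau+m\bar\tau}{1+m}=\tau+O(\ep).
\]

Now carry out the construction, with the same initial vectors, for all parameters in the closed disc of radius $\sqrt L\ep$ about $\tau$. The resulting class depends continuously on the parameter, and all estimates are uniform. By Brouwer's theorem some parameter yields exactly the class $\tau$. On this disc $L\ep^2$ changes by a factor $1+o(1)$, and $q\delta^2$ changes by $o(q\delta^2+\delta)$. So \eqref{test} proves the theorem.
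\end{proof}

\section{The Least Willmore Energy and its Minimizers}\label{sec:final}
\begin{theorem}\label{final}
For every $n\ge4$ the expansion \eqref{main} holds uniformly in $a$. In particular, for $n\ge5$ and fixed $a\notin\Z$,
\[
\cW_n(a+ib)=8\pi-(1+o(1))\,\frac{64\pi^4b^3e^{-2\pi b}}{\sin^2(\pi a)}.
\]
\end{theorem}
\begin{proof}
It suffices to show that every sequence with $b\to\infty$ has a subsequence along which \eqref{main} holds. So let $q\to q_*\in[0,\infty]$. For $0\le\delta\le1$ and $\cos^2\frac\varphi2=\delta$ we use the null vectors
\[
A_\circ=\frac{e_1-ie_2}{\sqrt2},\qquad
B_5=\delta A_\circ+\sqrt{1-\delta^2}\,\frac{e_3-ie_4}{\sqrt2},\qquad
B_4=\frac{e_1-i(e_2\cos\varphi+e_3\sin\varphi)}{\sqrt2}.
\]
Both pairs $(A_\circ,B_5)$ and $(A_\circ,B_4)$ have Hermitian product $\delta$. The first has $\sigma^2=1-\delta^2$. The second has $|A_\circ\cdot B_4|=1-\delta$ and $\sigma^2=2\delta(1-\delta)$. Up to phases and an orthogonal map, every pair of null vectors in $\C^3$ is of the second form. Moreover,
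\begin{equation}\label{psi4}
\sup_{0<\delta<1}\Big(\delta-\frac{q\delta^2}{2\delta(1-\delta)}\Big)=\psi_4(q),
\end{equation}
and for $0<q<2$ the supremum is attained only at $\delta=1-\sqrt{q/2}$.\vspace{2mm}

\emph{Upper bound for $\cW_n$.} We apply Theorem~\ref{constr}. For $n\ge5$ we use $B_5$, with any fixed $\delta<1$ if $q_*<\infty$, and with $\delta=1/(2q)$ if $q_*=\infty$. For $n=4$ and $q_*<2$ we use $B_4$ with any fixed $\delta\in(0,1)$. For $n=4$ and $q_*\ge2$ we use $B_5$ with $\delta=0$. In all cases the error $O(\ep^2)$ is $o(1/(1+q))$.\vspace{2mm}

\emph{Lower bound for $\cW_n$.} As $\psi_n\ge0$, only immersions with $W\le8\pi$ matter. We apply Theorem~\ref{inter}, take the limit along the sequence, and then let $R\to\infty$. For $q_*<\infty$ this gives
\begin{equation}\label{finite}
\limsup\cG\le\delta_*-q_*\delta_*^2/\sigma^2.
\end{equation}
The fraction is read as $0$ if its numerator vanishes. Otherwise \eqref{cost} forces $\sigma>0$. For $q_*=\infty$, inequality \eqref{cost} gives $\delta_*=0$, and
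\[
q\cG\le(\sigma+o(1))\sqrt{q\theta}-(1-\tfrac CR)\,q\theta+O(1/L).
\]
Maximizing over $q\theta$, we obtain
\begin{equation}\label{infinite}
\limsup q\cG\le\sigma^2/4.
\end{equation}
Since $\sigma^2\le1-\delta_*^2$, this proves the lower bound for $n\ge5$. For $n=4$ we may assume $\liminf(1+q)\cG>0$. Then both planes lie in a three-dimensional space, so $\sigma^2=2\delta_*(1-\delta_*)$. Now \eqref{infinite} excludes $q_*=\infty$, and \eqref{finite} with \eqref{psi4} finishes the proof.
\end{proof}

We call a sequence of conformal immersions of $T_\tau$ with $b\to\infty$ \emph{almost minimizing} if
\[
W=\cW_n(\tau)+o\big(be^{-\pi b}/(1+q)\big).
\]
This includes every sequence of minimizers; for their existence below $8\pi$ see \cite{KS2,KL}.

\begin{theorem}\label{shape}
Consider an almost minimizing sequence with $q\to q_*\in[0,\infty]$. If $n=4$, assume $q_*<2$. Then eventually $W<8\pi$, and the limits in Theorem~\ref{inter} are as follows.
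\begin{enumerate}
\item For $n\ge5$ we have $A\cdot B=0$. For $0<q_*<\infty$ the number $\delta_*$ is the unique root in $(0,1)$ of $(1-\delta_*^2)^2=2q_*\delta_*$. It equals $1$ for $q_*=0$, and $0$ for $q_*=\infty$.
\item For $n=4$ we have $\delta_*=1-\sqrt{q_*/2}$ and $|A\cdot B|=\sqrt{q_*/2}$.
\end{enumerate}
\end{theorem}
\begin{proof}
Theorem~\ref{final} gives $\cG/\psi_n(q)\to1$. Let $n\ge5$, and recall that $\sigma^2=1-\delta_*^2-|A\cdot B|^2$. For $q_*=0$, inequality \eqref{finite} forces $\delta_*=1$, and then $A\cdot B=0$. For $0<q_*<\infty$ it forces $A\cdot B=0$, and $\delta_*$ must maximize the strictly concave function which defines $\psi_n(q_*)$. For $q_*=\infty$, inequality \eqref{infinite} forces $\sigma=1$. Part 2 follows in the same way from \eqref{finite} and \eqref{psi4}.
\end{proof}

In part 1 the necks \eqref{neck} are the catenoids of Hoffman and Osserman \cite{HO}. For $q_*=0$ they are ordinary catenoids, and the two limit spheres coincide. For $q_*=\infty$ they are Lagrangian catenoids, and the two spheres meet orthogonally in two points.

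We call a torus \emph{equivariant} if a non-trivial one-parameter group of translations of $T_\tau$ is induced by M\"obius transformations.

\begin{corollary}
Let $0<q_1<q_2<2$, and let $b$ be sufficiently large.
\begin{enumerate}
\item If $q\ge q_1$, then $\cW_5(\tau)<\cW_4(\tau)$.
\item If $q_1\le q\le q_2$, then $\cW_4(\tau)<8\pi$, and no minimizer in $\R^4$ is equivariant.
\end{enumerate}
\end{corollary}
\begin{proof}
We have $2\delta(1-\delta)<1-\delta^2$ for $\delta<1$. So $(1+q)(\psi_5-\psi_4)$ is positive for $q>0$. It is continuous and tends to $\frac14$ at infinity. Now \eqref{main} proves part 1 and the inequality in part 2.

Suppose there is a sequence of equivariant minimizers with $b\to\infty$ and $q_*\in[q_1,q_2]$. For each of them the M\"obius invariant density $e^{2u}|H|^2+\Delta u$ is constant in some direction. At the neck the rescaled functions $e^u$ converge in $L^2_{\rm loc}$ to $e^{u_N}$, where
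\[
e^{2u_N}=2\cosh(2y)+2\delta_*-2\Re(A\cdot B\,e^{2ix})>0.
\]
The proof of Lemma~\ref{factor} bounds $u-U$ in $L^2$ on every level. So the rescaled $u$ converge to $u_N$ in $L^1_{\rm loc}$, and the densities converge to $\Delta u_N$ as distributions. This limit is constant in some direction and has finite positive mass on the cylinder. Hence it does not depend on $x$. Then $\partial_xu_N$ is harmonic and decays at both ends, so it vanishes. This gives $A\cdot B=0$, contrary to Theorem~\ref{shape}.
\end{proof}

The constrained Willmore tori of \cite{KPS} come from solutions of the sinh-Gordon equation which are constant in one direction, so they are equivariant. By part 2 they do not minimize in $\R^4$ in these classes. This agrees with the announcement in \cite{KPS} of a second family of smaller energy. Formula \eqref{main} gives the expansion which that family must have in order to be minimizing.

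\end{document}
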